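\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{warning}[theorem]{Warning}

\newcommand{\Cbb}{{\mathbb{C}}}
\newcommand{\Qbb}{{\mathbb{Q}}}
\newcommand{\cB}{{\mathscr B}}
\newcommand{\cD}{{\mathscr D}}
\newcommand{\cM}{{\mathscr M}}
\newcommand{\cO}{{\mathscr O}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\title{Simple vanishing cycles and the {\L}ojasiewicz exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic function on a complex manifold, with critical
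locus of any dimension. We prove that the perverse sheaf of vanishing
cycles of $f$ can be simple only if the critical scheme is
nonsingular. In fact, this scheme is nonsingular at a point if and
only if the monodromy acts on the sheaf as a scalar near that point.

This is a consequence of a sharp inequality: if the monodromy
satisfies an equation of degree $L$, then $|f|^L\le C\|df\|^{L+1}$,
and in particular the multiplicity of $f$ is at most $L+1$.

It follows that the Donaldson--Thomas sheaf of a singular scheme is
never simple. Its Euler characteristic is much less sensitive: we give
a nonreduced critical scheme whose Behrend function is
identically~$-1$.
\end{abstract}

\maketitle


\section{Introduction}\label{intro}

\subsection{}
Let $X$ be a connected complex manifold of dimension $n$, and let $f$
be a nonconstant holomorphic function on $X$. We denote by $J$ the
ideal generated by the partial derivatives of $f$, and by $Y$ the {\em
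critical scheme,\/} that is, the union of those connected components
of the analytic subspace defined by $J$ whose points lie in
$f^{-1}(0)$. The vanishing cycles form a perverse sheaf
$\Phi=\phi_f\Cbb_X[n-1]$ supported on $Y$, with a monodromy
automorphism $T$.

If $Y$ is nonsingular, then $f$ is locally a sum of $r$ squares of
coordinates, $\Phi$ is a shifted local system of rank one, and
$T=(-1)^r$. The problem considered in this note is the converse. Can
$\Phi$ be a simple perverse sheaf, for example the intersection
complex of $Y$, when $Y$ is singular?

For isolated critical points the answer is no, since the length of
$\Phi$ is the Milnor number. The case of a curve with constant
coefficients is already an instance of a conjecture of Fern\'andez de
Bobadilla, which predicts that a one-dimensional critical locus is
smooth if the cohomology of the Milnor fiber is constant along it; see
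\cite{Bob}, and \cite{HM} for partial results. In higher dimension a
simple perverse sheaf need not have constant stalks at all, and we
know of no published result on the question. The following statement
answers it, with no hypothesis on $Y$ or on the stalks.
\smallskip

\noindent{\bf Theorem I.}
The scheme $Y$ is nonsingular at a point $x$ if and only if $T$ acts
on $\Phi$ as a scalar in a neighborhood of $x$. In particular, $\Phi$
is simple if and only if $Y$ is nonempty, connected and nonsingular.
\smallskip

When $Y$ has pure dimension $d$, this says that the image of
$T-(-1)^{n-d}$, which is both a subobject and a quotient of $\Phi$,
has support {\em equal\/} to the singular locus of the scheme $Y$
(Corollary~\ref{support}).

\subsection{}
Theorem~I is obtained from the case $L=1$ of a relation between the
monodromy and the {\L}ojasiewicz gradient inequality.
\smallskip

\noindent{\bf Theorem II.}
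Let $x\in Y$, and assume that $Q(T)=0$ on $\Phi$ near $x$, for a
nonzero polynomial $Q$ of degree $L$. Then $f^L$ is integral over
$J^{L+1}$ at $x$. Consequently $\mult_x f\le L+1$, and there is a
constant $C$ such that
\[
|f(z)|^L\le C\,\|df(z)\|^{L+1}\qquad\text{for $z$ near $x$.}
\]

Both bounds are attained for every $L\ge 1$ (Example~\ref{sharp}). The
inequality extends to vanishing cycles with coefficients in a pure
Hodge module, and hence to functions on singular spaces
(Theorem~\ref{main}, Corollary~\ref{singular}).

The closest earlier results are due to A'Campo. He proved that the
Lefschetz number of the monodromy of the Milnor fiber $F_x$ vanishes
at a critical point \cite{AC1}, and that the same holds for its $k$-th
power if $0<k<\mult_x f$ \cite{AC2}. These numbers satisfy a linear
recurrence of order $L+1$, so his theorem gives the bound on the
multiplicity whenever $\chi(F_x)\ne0$; it also gives Theorem~I for
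isolated critical points. Lefschetz numbers give no information when
they all vanish, as they do if $\Phi$ has trivial monodromy. For
isolated critical points, the {\L}ojasiewicz exponent was computed by
Teissier in terms of the polar curve \cite{Te}, and the polar curve
was related to the monodromy by Gabri\'elov \cite{Ga}.

The hypothesis of Theorem~II is topological. By contrast, the
multiplicity itself is not preserved by topological right equivalence,
according to the recent examples in \cite{OAI}; see
Remark~\ref{topeq}.

\subsection{}
Critical schemes are the local models for moduli spaces in
Donaldson--Thomas theory, and their sheaves of vanishing cycles may be
glued to a global perverse sheaf \cite{BBDJS}. This sheaf and the
intersection complex have both been used to define Gopakumar--Vafa
invariants, in \cite{MT} and \cite{HST} respectively. Theorem~I
implies that on an irreducible moduli scheme the two sheaves can agree
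only if the scheme is nonsingular (Corollary~\ref{DT}).

The pointwise Euler characteristic of $\Phi$ is Behrend's function
$\nu_Y$ \cite{Be}. Ricolfi proved that a scheme whose Behrend function
is a constant sign is generically reduced \cite{Ri}. One may ask
whether such a scheme must be reduced, which would be a numerical
counterpart of Theorem~I. This fails, even for critical schemes.
\smallskip

\noindent{\bf Theorem III.}
There is a cubic form in seven variables whose critical scheme $Y$ is
not reduced, and for which $\nu_Y$ is identically $-1$.

\subsection{}
The proof of Theorem~II is short, given M.~Saito's results on the
Hodge filtration and the $V$-filtration \cite{Sa1}. We use the
classical principle that multiplication by $f$ is the symbol of the
logarithm of the monodromy; for isolated singularities this appears in
the work of Scherk \cite{Sc} and Varchenko \cite{Va}. Our observation
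is that an equation for the monodromy produces an operator which
preserves one step of the $V$-filtration, and to which the
Cayley--Hamilton theorem may be applied.

We do not prove Bobadilla's conjecture. Of the situations with
constant Milnor fiber cohomology, our argument only reaches those in
which this cohomology is that of a sphere (Remark~\ref{spheres}).


\section{The inequality}\label{ineq}

The statements in this section are local. We take $X$ to be a
neighborhood of a point $x$ of $\Cbb^n$ with $f(x)=0$, and shrink it
when necessary. The coordinates are $z_1,\dots,z_n$, and
$f_i=\partial f/\partial z_i$.

\subsection{Two filtrations}\label{filt}
Let $(\cM,F)$ be the filtered left $\cD_X$-module underlying a
polarizable pure Hodge module, and let $K$ be the corresponding
perverse sheaf with complex coefficients. The filtration $F$ is good,
so that $\gr^F\cM$ is a coherent module over $\cO_X[\xi_1,\dots,\xi_n]$.
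Its support is the characteristic variety $\Ch(\cM)\subseteq T^*X$.

For Theorems~I and~II we only need the case $\cM=\cO_X$, with
$F_{-1}\cM=0$ and $F_0\cM=\cM$; this is a Hodge module by
\cite[Th\'eor\`eme~5.4.3]{Sa1}. In this case $K=\Cbb_X[n]$, and
$\Ch(\cM)$ is the zero-section.

The direct image of $\cM$ under the graph embedding of $f$ is
$\cB=\bigoplus_{j\ge0}\cM\,\partial_t^j$. The operator $\partial_t$
acts on it by raising $j$, and
\[
\partial_{z_i}(u\,\partial_t^j)
=(\partial_{z_i}u)\,\partial_t^j-f_iu\,\partial_t^{j+1},
\qquad
t\,(u\,\partial_t^j)=fu\,\partial_t^j-ju\,\partial_t^{j-1}.
\]
Up to a shift, which plays no role here, its Hodge filtration is
$F_p\cB=\bigoplus_j(F_{p-j}\cM)\,\partial_t^j$.

The module $\cB$ also carries the $V$-filtration of Kashiwara and
Malgrange, which is decreasing, exhaustive, and indexed by $\Qbb$. We
write $F_pV^\alpha=F_p\cB\cap V^\alpha$ and
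$\gr_V^\alpha=V^\alpha/V^{>\alpha}$. The following facts are all that
we will use.
\begin{itemize}
\item[(V1)] Each $V^\alpha$ is a $\cD_X$-submodule of $\cB$, with
$tV^\alpha\subseteq V^{\alpha+1}$ and $\partial_tV^\alpha\subseteq
V^{\alpha-1}$. There is an integer $e>0$ such that
$V^\alpha=V^{\lceil e\alpha\rceil/e}$ for all~$\alpha$.
\item[(V2)] The operator $\partial_tt-\alpha$ is nilpotent on
$\gr_V^\alpha$. The Riemann--Hilbert correspondence takes the regular
holonomic module $\bigoplus_{0\le\alpha<1}\gr_V^\alpha$ to the
perverse sheaf $\phi_fK[-1]$, and takes $\exp(-2\pi i\,\partial_tt)$
to the monodromy~$T$.
\item[(H1)] $t\,(F_pV^\alpha)=F_pV^{\alpha+1}$ for all $p$ and all
$\alpha>0$.
\item[(H2)] For $0<\alpha\le1$, the filtration induced by $F$ on the
$\cD_X$-module $\gr_V^\alpha$ is good.
\end{itemize}
For (V1) and (V2), see \cite{Ka}, \cite{Ma}, and \cite[\S3]{Sa1}.
Properties (H1) and (H2) belong to the condition of being
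quasi-unipotent and regular along $f$ \cite[3.2.1]{Sa1}, which is part
of the definition of a Hodge module \cite[\S5.1]{Sa1}. We have
translated them to left modules and decreasing $V$-filtrations.

\subsection{Finite generation}
We now pass to stalks at $x$, without changing notation; $\cO$ is the
local ring at $x$, and $\fm$ is its maximal ideal. We have
\[
\gr^F\cB=(\gr^F\cM)[\tau],
\]
a graded module over the commutative ring
$\cO[\xi_1,\dots,\xi_n,\tau]$. By the formulas in \S\ref{filt}, the
operators $t$, $\partial_t$, $\partial_{z_i}$ raise $F$ by $0$, $1$,
$1$ respectively, and they induce on $\gr^F\cB$ the multiplications by
\[
f,\qquad \tau,\qquad \eta_i:=\xi_i-f_i\tau.
\]
Thus $\gr^F\cD_X$ acts through the subring
$S=\cO[\eta_1,\dots,\eta_n]$. For each $\alpha$,
\[
G^\alpha:=\gr^FV^\alpha\subseteq\gr^F\cB
\]
is a graded $S$-submodule, and
$G^\alpha/G^{>\alpha}=\gr^F\gr_V^\alpha$.

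\begin{lemma}\label{fingen}
The $S$-module $G^1$ is finitely generated.
\end{lemma}

\begin{proof}
By (H1), $G^{\alpha+1}=fG^\alpha$ for $\alpha>0$. By (H2), the
$S$-module $G^\alpha/G^{>\alpha}$ is finitely generated for
$0<\alpha\le1$; multiplying by $f$, we see that the same holds for
$1<\alpha<2$. By (V1) there are only finitely many jumps between $1$
and $2$. Therefore $G^1/fG^1=G^1/G^2$ is finitely generated.

Lift finitely many homogeneous generators to $G^1$, and let $G'$ be
the submodule they generate. In each degree $p$ we have
$G^1_p=G'_p+fG^1_p$. The $\cO$-module $G^1_p$ is finitely generated,
since it is a submodule of $\gr^F_p\cB$. As $f\in\fm$, Nakayama's
lemma gives $G^1_p=G'_p$.
\end{proof}

\begin{lemma}\label{stable}
Assume that $Q(T)=0$ on $\phi_fK[-1]$, for a nonzero polynomial $Q$ of
degree $L$. Then multiplication by $f^L\tau^{L+1}$ maps $G^1$ into
itself.
\end{lemma}

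\begin{proof}
For $0\le\alpha<1$, let $m_\alpha$ be the multiplicity of $e^{-2\pi
i\alpha}$ as a root of $Q$. These roots are distinct, so $\sum_\alpha
m_\alpha\le L$. The function $Q(e^{-2\pi is})$ vanishes to order
exactly $m_\alpha$ at $s=\alpha$, and $\partial_tt-\alpha$ is
nilpotent on $\gr_V^\alpha$. Hence $Q(\exp(-2\pi i\,\partial_tt))$
acts on $\gr_V^\alpha$ as the product of
$(\partial_tt-\alpha)^{m_\alpha}$ and an invertible operator. By (V2),
it follows that
\[
(\partial_tt-\alpha)^{m_\alpha}\,V^\alpha\subseteq V^{>\alpha}
\qquad(0\le\alpha<1).
\]
Choose a monic polynomial $P(s)$ of degree $L$ divisible by
$\prod_\alpha(s-\alpha)^{m_\alpha}$. Applying the factors in order of
increasing $\alpha$, we find $P(\partial_tt)V^0\subseteq V^1$. Since
$\partial_tV^1\subseteq V^0$, the operator
\[
P(\partial_tt)\,\partial_t
\]
maps $V^1$ into itself. It maps $F_p\cB$ into $F_{p+L+1}\cB$, and
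induces multiplication by $(\tau f)^L\tau$ on $\gr^F\cB$. The
statement follows.
\end{proof}

\subsection{The integral equation}

\begin{theorem}\label{main}
Assume that $Q(T)=0$ on $\phi_fK[-1]$ near $x$, for a nonzero
polynomial $Q$ of degree $L$. Then there are polynomials
$a_i(z,\eta)\in S$, $i=1,\dots,k$, with $a_i$ homogeneous of degree
$i(L+1)$ in $\eta$, such that
\begin{equation*}
\tag{*}
f(z)^{kL}+\sum_{i=1}^ka_i\bigl(z,\xi-df(z)\bigr)\,f(z)^{(k-i)L}=0
\end{equation*}
for all $(z,\xi)\in\Ch(\cM)$ with $z$ near $x$ and $f(z)\ne0$. In
particular, there is a constant $C$ such that
\[
|f(z)|^L\le C\,\|df(z)-\xi\|^{L+1}
\]
for all $(z,\xi)\in\Ch(\cM)$ with $z$ near $x$.
\end{theorem}

\begin{proof}
Put $h=f^L\tau^{L+1}$. By Lemma~\ref{fingen}, $G^1$ has homogeneous
generators $g_1,\dots,g_k$, say of degrees $d_1,\dots,d_k$. By
Lemma~\ref{stable}, $hg_i=\sum_jc_{ij}g_j$ with $c_{ij}\in S$
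homogeneous of degree $L+1+d_i-d_j$. Therefore $G^1$ is annihilated by
\[
\Delta=\det(h\delta_{ij}-c_{ij})=h^k+a_1h^{k-1}+\cdots+a_k,
\]
where $a_i\in S$ is homogeneous of degree $i(L+1)$.

Let $u\in F_p\cM$, viewed as an element of $F_p\cB$. The
$V$-filtration is exhaustive, so (V1) shows that $f^Nu=t^Nu$ lies in
$F_pV^1$ for $N\gg0$. Apply this to representatives of finitely many
generators of $\gr^F\cM$. We obtain an $N$ such that $f^N\Delta$
annihilates the submodule $\gr^F\cM$ of $(\gr^F\cM)[\tau]$.

Now expand $\Delta=\sum_j\Delta_j\tau^j$ with $\Delta_j\in\cO[\xi]$.
Each $f^N\Delta_j$ annihilates $\gr^F\cM$, and hence vanishes on
$\Ch(\cM)$ over a neighborhood of $x$. The same is then true of
$f^N\sum_j\Delta_j$. Since $\sum_j\Delta_j$ is the value of $\Delta$
at $\tau=1$, this is~(*).

Every root $w$ of $w^k+a_1w^{k-1}+\cdots+a_k$ satisfies
$|w|\le2\max_i|a_i|^{1/i}$. The coefficients of the polynomials $a_i$
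are bounded near $x$, so the inequality follows where $f(z)\ne0$. It
is evident where $f(z)=0$, provided $L>0$. If $L=0$, then
$\phi_fK=0$, so $\cM$ has no direct summand supported on $f^{-1}(0)$;
in this case $V^0=V^1$, and $V^1$ is a $\cD_X\langle
t,\partial_t\rangle$-submodule of $\cB$ with quotient supported on
$t=0$. By the decomposition by strict support \cite[\S5.1]{Sa1}, this
quotient is zero. We may then take $N=0$, and (*) holds also where
$f(z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~II]
Take $\cM=\cO_X$. Then (*) holds with $\xi=0$ wherever $f\ne0$, and
hence identically near $x$. Since $a_i(z,-df)\in J^{i(L+1)}$, it is an
equation of integral dependence of $f^L$ over $J^{L+1}$. The
inequality is the one in Theorem~\ref{main}.

Let $m=\mult_xf$. The elements of $J^{L+1}$ vanish to order at least
$(L+1)(m-1)$ at $x$, and comparing orders in an equation of integral
dependence shows that the same is true of $f^L$. Thus
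$Lm\ge(L+1)(m-1)$, that is, $m\le L+1$.
\end{proof}

\subsection{Consequences and examples}

\begin{corol}\label{singular}
Let $Z\subseteq X$ be an irreducible closed analytic subset containing
$x$, with nonsingular locus $Z^\circ$ and intersection complex $IC_Z$.
If the monodromy of $\phi_fIC_Z[-1]$ satisfies an equation of degree
$L$ near $x$, then
\[
|f(z)|^L\le C\,\|d(f|_{Z^\circ})(z)\|^{L+1}
\qquad\text{for $z\in Z^\circ$ near $x$,}
\]
where the norm is induced by the metric of $\Cbb^n$.
\end{corol}

\begin{proof}
The complex $IC_Z$ underlies a polarizable pure Hodge module
\cite[Theorem~3.21]{Sa2}, whose characteristic variety contains the
conormal bundle of $Z^\circ$. The norm of $d(f|_{Z^\circ})(z)$ is the
distance from $df(z)$ to the conormal space at $z$, so
Theorem~\ref{main} applies.
\end{proof}

\begin{corol}\label{isolated}
Assume that $f$ has an isolated critical point at $x$, and let $L$ be
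the degree of the minimal polynomial of the monodromy on $\widetilde
H^{n-1}(F_x,\Cbb)$. Then $\|df(z)\|\ge c\,\|z-x\|^L$ near $x$, for
some $c>0$.
\end{corol}

\begin{proof}
Here $\Phi$ is the skyscraper sheaf with stalk $\widetilde
H^{n-1}(F_x,\Cbb)$. Let $\rho$ be the least exponent in an inequality
$\|df\|\ge c\,\|z-x\|^\rho$. By \cite[\S1.7]{Te}, the least exponent
in an inequality $\|df\|\ge c\,|f|^\theta$ is $\theta=\rho/(\rho+1)$.
Theorem~II gives $\theta\le L/(L+1)$, and hence $\rho\le L$.
\end{proof}

\begin{example}\label{sharp}
Let $f=z_1^m$, with $m\ge2$. The monodromy is semisimple, and its
eigenvalues are the $m$-th roots of unity other than $1$. So we may
take $L=m-1$. Then $f^L$ generates $J^{L+1}$, and $\mult_0f=L+1$.
\end{example}

\begin{example}
For $f=z_1^m+\cdots+z_n^m$ we have $T^m=1$, and
Corollary~\ref{isolated} bounds $\rho$ by $m$. The actual value is
$m-1$. The classical bound for $\rho$ by the Milnor number gives
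$(m-1)^n$.
\end{example}


\section{Scalar monodromy}\label{scalar}

\subsection{The criterion}
We return to the notation of the introduction. The implication
(1)$\Rightarrow$(2) in the next lemma says that a function with
{\L}ojasiewicz exponent $\frac12$ is Morse--Bott. This is known, even
on Banach spaces \cite{Fe}; we include the argument in the case we
need.

\begin{lemma}\label{MB}
For $x\in Y$, the following are equivalent.
\begin{enumerate}
\item $f$ is integral over $J^2$ at $x$.
\item $f=z_1^2+\cdots+z_r^2$ in suitable coordinates centered at $x$.
\item $Y$ is nonsingular at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Morse lemma with parameters, we may write
\[
f=z_1^2+\cdots+z_r^2+g(z_{r+1},\dots,z_n),\qquad g\in\fm^3,
\]
where $r$ is the rank of the Hessian at $x$. Let $J(g)$ be the
Jacobian ideal of $g$ in $\Cbb\{z_{r+1},\dots,z_n\}$. Clearly (2)
implies (1) and (3), so it suffices to show that each of (1) and (3)
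forces $g=0$.

Assume (1). Setting $z_1=\cdots=z_r=0$ in an equation of integral
dependence, we see that $g$ is integral over $J(g)^2$. If $g\ne0$,
then $\ord g\ge2(\ord g-1)$, which contradicts $\ord g\ge3$.

Assume (3). The germ of $Y$ is the subspace of $\Cbb^{n-r}$ defined by
$J(g)\subseteq\fm^2$, so its tangent space has dimension $n-r$. As $Y$
is nonsingular, $J(g)=0$, and hence $g=0$.
\end{proof}

\begin{proof}[Proof of Theorem~I]
Assume that $T$ is a scalar near $x$. By Theorem~II with $L=1$, $f$ is
integral over $J^2$, so $Y$ is nonsingular at $x$ by Lemma~\ref{MB}.

Conversely, if $Y$ is nonsingular at $x$, then $f=z_1^2+\cdots+z_r^2$
near $x$. Its Milnor fiber along $Y$ is homotopy equivalent to
$S^{r-1}$, and the monodromy is the antipodal map. Therefore, near $x$,
\begin{equation*}
\tag{$\dagger$}
\Phi\cong\Cbb_Y[n-r],\qquad T=(-1)^r.
\end{equation*}

Next assume that $\Phi$ is simple. It is nonzero and indecomposable,
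so $Y$ is nonempty and connected. Let $\lambda$ be an eigenvalue of
$T$ on the cohomology of a nonzero stalk. The endomorphism $T-\lambda$
of $\Phi$ is not invertible, and hence is zero. By the first part, $Y$
is nonsingular. Finally, if $Y$ is nonempty, connected and
nonsingular, then $\Phi$ is a shifted local system of rank one on $Y$
by ($\dagger$), so it is simple.
\end{proof}

\begin{corol}\label{support}
Assume that $Y$ has pure dimension $d$, and let $\Phi'$ be the image
of $T-(-1)^{n-d}$ in the category of perverse sheaves. Then the
support of $\Phi'$ is the singular locus of the scheme $Y$.
\end{corol}

\begin{proof}
Taking the image commutes with restriction to open sets. Thus $x\in Y$
lies outside the support of $\Phi'$ if and only if $T=(-1)^{n-d}$ near
$x$. By Theorem~I and ($\dagger$), this happens if and only if $Y$ is
nonsingular at~$x$.
\end{proof}

\subsection{Remarks}

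\begin{warning}
The hypothesis in Theorem~I concerns $T$ as an endomorphism of the
perverse sheaf, and cannot be tested on the cohomology of the stalks.
Let $f=z_1\cdots z_m$, with $m\ge3$. Each Milnor fiber is homotopy
equivalent to a torus on which the monodromy acts by a translation, so
$T$ is the identity on the cohomology of every stalk. Nevertheless $Y$
is singular. In this example Theorem~II detects a Jordan block: it
shows that $(T-1)^{m-2}\ne0$ near the origin.
\end{warning}

\begin{remark}\label{spheres}
The stalks do suffice if $\Phi$ has only one nonzero cohomology sheaf.
For example, assume that $F_x$ has the rational homology of $S^{r-1}$
for all $x\in Y$, with $r$ fixed. The Lefschetz number of the
monodromy vanishes \cite{AC1}, so $T=(-1)^r$ on every stalk, and
therefore on $\Phi$. It follows that $Y$ is nonsingular.
\end{remark}

\begin{remark}\label{topeq}
If two germs satisfy $f'=f\circ\varphi$ for a homeomorphism germ
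$\varphi$, then $\varphi$ identifies their sheaves of vanishing cycles
together with their monodromies. So the bounds in Theorem~II hold
throughout a class of topological right equivalence. Also, by
Theorem~I, a germ which is topologically right equivalent to a nonzero
quadratic form of any rank is analytically equivalent to that form.
\end{remark}


\section{The Donaldson--Thomas sheaf, and Behrend's function}\label{DTsec}

\subsection{}
Let now $Y$ be an oriented algebraic d-critical locus over $\Cbb$; in
particular, $Y$ is covered by critical schemes of functions $f$ on
nonsingular varieties $X$. By \cite[Theorem~6.9]{BBDJS}, $Y$ carries a
perverse sheaf $P_Y$ with an automorphism $T_Y$. On each chart, the
pair $(P_Y,T_Y)$ is isomorphic to $(\Phi,(-1)^{\dim X}T)$ tensored
with a local system of rank one.

\begin{corol}\label{DT}
The sheaf $P_Y$ is simple if and only if $Y$ is nonempty, connected
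and nonsingular. If $Y$ has pure dimension $d$, then the support of
the image of $T_Y-(-1)^d$ is the singular locus of $Y$.
\end{corol}

\begin{proof}
On a chart with $f=0$, the scheme $Y$ is nonsingular, $P_Y$ is a
shifted local system of rank one, and $T_Y=(-1)^{\dim Y}$. On the
other charts we may use \S\ref{scalar}. If $P_Y$ is simple, then $T_Y$
is a scalar, as in the proof of Theorem~I, so $Y$ is nonsingular. The
converse follows from ($\dagger$), and the last assertion follows from
Corollary~\ref{support}.
\end{proof}

Suppose in particular that $Y$ is pure-dimensional, generically
reduced and singular. Then $P_Y$ has a nonzero subobject with nowhere
dense support. Hence it is not the intersection complex of any local
system on a dense open subset of $Y$.

\subsection{}
For the critical scheme of a function on an $n$-dimensional
nonsingular variety, Behrend's function is given by
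\[
\nu_Y(x)=(-1)^n\bigl(1-\chi(F_x)\bigr)
\]
(\cite[\S1.2]{Be}, based on \cite{PP}). We use this formula to show
that $\nu_Y$ can miss embedded components altogether.

\begin{proof}[Proof of Theorem~III]
On $\Cbb^7$, with coordinates $a,b,c,d,y_0,y_1,y_2$, let
\[
u=\begin{pmatrix}a\\ b\end{pmatrix},\qquad
v=\begin{pmatrix}c\\ d\end{pmatrix},\qquad
A=\begin{pmatrix}y_0&y_1\\ y_1&y_2\end{pmatrix},
\]
and consider
\[
f=u^tAv=y_0\,ac+y_1(ad+bc)+y_2\,bd.
\]
The ideal $J$ is generated by $ac$, $ad+bc$, $bd$ and the entries of
$Au$ and $Av$. All these generators are quadrics, and $ad$ is not a
linear combination of them, so $ad\notin J$. On the other hand,
\[
(ad)^2=ad\,(ad+bc)-(ac)(bd)\in J.
\]
Thus $Y$ is not reduced.

The first three generators are the coefficients of the product of the
binary linear forms with coefficients $u$ and $v$. Hence $u=0$ or
$v=0$ at each point $x$ of $Y$. We verify that $\chi(F_x)=0$ in all
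cases.

If $u\ne0$ at $x$, then $v=0$ and $Au=0$ at $x$. The linear map
$A\mapsto Au$ from symmetric matrices to $\Cbb^2$ is surjective.
Therefore the entries $w_1,w_2$ of $Au$, together with $c,d$, are part
of a coordinate system at $x$. In these coordinates $f=w_1c+w_2d$, so
$F_x$ is homotopy equivalent to $S^3$, and $\chi(F_x)=0$. The case
$v\ne0$ is symmetric.

If $u=v=0$ at $x$, consider the action of the circle given by
\[
(u,v,A)\mapsto(e^{i\theta}u,e^{-i\theta}v,A).
\]
It preserves $f$ and the balls centered at $x$, and it is free where
$f\ne0$. So the circle acts freely on the compact manifold with
boundary $F_x$, and again $\chi(F_x)=0$.

It follows that $\nu_Y=(-1)^7=-1$ at every point of $Y$.
\end{proof}


\begin{thebibliography}{BBDJS}

\bibitem[AC1]{AC1} N.~A'Campo, {\em Le nombre de Lefschetz d'une
monodromie,} Indag. Math. {\bf 35} (1973), 113--118.

\bibitem[AC2]{AC2} N.~A'Campo, {\em La fonction z\^eta d'une
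monodromie,} Comment. Math. Helv. {\bf 50} (1975), 233--248.

\bibitem[Be]{Be} K.~Behrend, {\em Donaldson--Thomas type invariants
via microlocal geometry,} Ann. of Math. (2) {\bf 170} (2009),
1307--1338.

\bibitem[BBDJS]{BBDJS} C.~Brav, V.~Bussi, D.~Dupont, D.~Joyce,
B.~Szendr\H{o}i, {\em Symmetries and stabilization for sheaves of
vanishing cycles,} J. Singul. {\bf 11} (2015), 85--151.

\bibitem[Fe]{Fe} P.~M.~N.~Feehan, {\em On the Morse--Bott property of
analytic functions on Banach spaces with {\L}ojasiewicz exponent one
half,} Calc. Var. Partial Differential Equations {\bf 59} (2020).

\bibitem[FdB]{Bob} J.~Fern\'andez de Bobadilla, {\em Topological
equisingularity of hypersurfaces with 1-dimensional critical set,}
Adv. Math. {\bf 248} (2013), 1199--1253.

\bibitem[Ga]{Ga} A.~M.~Gabri\'elov, {\em Polar curves and intersection
matrices of singularities,} Invent. Math. {\bf 54} (1979), 15--22.

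\bibitem[HM]{HM} B.~Hepler, D.~B.~Massey, {\em Some special cases of
Bobadilla's conjecture,} Topology Appl. {\bf 217} (2017), 59--69.

\bibitem[HST]{HST} S.~Hosono, M.-H.~Saito, A.~Takahashi, {\em Relative
Lefschetz action and BPS state counting,} Internat. Math. Res. Notices
(2001), 783--816.

\bibitem[Ka]{Ka} M.~Kashiwara, {\em Vanishing cycle sheaves and
holonomic systems of differential equations,} Lecture Notes in Math.
{\bf 1016}, Springer, 1983, 134--142.

\bibitem[Ma]{Ma} B.~Malgrange, {\em Polyn\^omes de Bernstein--Sato et
cohomologie \'evanescente,} Ast\'erisque {\bf 101--102} (1983),
243--267.

\bibitem[MT]{MT} D.~Maulik, Y.~Toda, {\em Gopakumar--Vafa invariants
via vanishing cycles,} Invent. Math. {\bf 213} (2018), 1017--1097.

\bibitem[OAI]{OAI} OpenAI, {\em Ambiently homeomorphic isolated
hypersurfaces of multiplicities two and three,} preprint, September
2026, \texttt{github.com/openai/math}.

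\bibitem[PP]{PP} A.~Parusi\'nski, P.~Pragacz, {\em Characteristic
classes of hypersurfaces and characteristic cycles,} J. Algebraic
Geom. {\bf 10} (2001), 63--79.

\bibitem[Ri]{Ri} A.~T.~Ricolfi, {\em A sign that used to annoy me, and
still does,} J. Geom. Phys. {\bf 195} (2024).

\bibitem[Sa1]{Sa1} M.~Saito, {\em Modules de Hodge polarisables,}
Publ. Res. Inst. Math. Sci. {\bf 24} (1988), 849--995.

\bibitem[Sa2]{Sa2} M.~Saito, {\em Mixed Hodge modules,} Publ. Res.
Inst. Math. Sci. {\bf 26} (1990), 221--333.

\bibitem[Sc]{Sc} J.~Scherk, {\em On the monodromy theorem for isolated
hypersurface singularities,} Invent. Math. {\bf 58} (1980), 289--301.

\bibitem[Te]{Te} B.~Teissier, {\em Vari\'et\'es polaires. I.
Invariants polaires des singularit\'es d'hypersurfaces,} Invent. Math.
{\bf 40} (1977), 267--292.

\bibitem[Va]{Va} A.~N.~Varchenko, {\em On the monodromy operator in
vanishing cohomology and the operator of multiplication by $f$ in the
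local ring,} Dokl. Akad. Nauk SSSR {\bf 260} (1981), 272--276.

\end{thebibliography}

\end{document}
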